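\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the number of solutions of the Gelfand problem \\ for nearcritical values of the parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study classical solutions of the Dirichlet problem for $-\Delta u=\lambda f(u)$, where $f$ is convex and superlinear. If the extremal solution is bounded, the branch of minimal solutions turns back at the critical value $\lambda^*$, which gives two solutions for $\lambda$ slightly below $\lambda^*$. The question is whether there are any others. For $f$ of supercritical growth, the known uniform bounds do not decide this, because they require control of the Morse index.

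We prove that there are exactly two solutions for $f(u)=e^u$ in every smooth bounded domain in $\R^3$. The same holds for supercritical nonlinearities in star-shaped domains of any dimension $n\ge3$. For general $f$ the answer is negative in every domain: after changing $f$ for large values of its argument, one obtains infinitely many solutions for every $\lambda\in(0,\lambda^*)$.

The proof begins with an argument used by Kozlov, Kuznetsov and Lokharu for nearcritical water waves, which shows that all solutions are close to the extremal one in an integral sense. To pass to uniform closeness in an arbitrary three-dimensional domain, we establish an a priori bound for the Dirichlet integral of solutions of $-\Delta u=e^u$. It involves no assumption on stability or on the shape of the domain.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the equation $-\Delta u=\lambda f(u)$ in a bounded domain with zero boundary values. In three dimensions and with $f(u)=e^u$, it describes the steady temperature of a reacting mixture in a vessel \cite{Ge}. Steady states exist only up to a critical value $\lambda^*$ of the parameter, which is the ignition threshold.

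Our aim is to find {\it all}\/ solutions when $\lambda$ is close to $\lambda^*$. The plan comes from the work \cite{KKL} of Kozlov, Kuznetsov and Lokharu on water waves whose Bernoulli constant is nearly critical. They test the equation against the positive fundamental eigenfunction of the linearized problem. The nonlinear remainder has a sign, and so all the waves in question are small in an integral sense. A bound on the slope, which is among their hypotheses, makes the smallness uniform, and then a local analysis lists the waves. The first and last steps carry over to our problem. The middle one needs new arguments, because a supercritical equation may have tall, thin spikes or filaments that integral norms do not detect.

\subsection{Statement of the Problem}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain with $C^\infty$ boundary and outer normal $\nu$, and let $\delta(x)=\dist(x,\partial\Omega)$. We call $f\in C^\infty[0,\infty)$ {\it admissible}\/ if
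\[
f(0)>0,\qquad f'\ge0,\qquad f''>0\ \text{on}\ (0,\infty),\qquad f(t)/t\to\infty\ \text{as}\ t\to\infty,
\]
and we put $F(t)=\int_0^tf(s)\D s$. For $\lambda>0$, problem ${\rm P}_\lambda$ is
\begin{equation}\label{P}
-\Delta u=\lambda f(u),\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Solutions are always classical, that is, $u\in C^2(\bar\Omega)$. Let $\lambda^*$ be the supremum of those $\lambda$ for which a solution exists. We address the following question.

\medskip\noindent
{\it Suppose that ${\rm P}_{\lambda^*}$ has a solution. Does ${\rm P}_\lambda$ have exactly two solutions for all $\lambda<\lambda^*$ sufficiently close to $\lambda^*$?}

\subsection{Background}

The question belongs to the circle of problems about the critical value discussed by Brezis \cite{Br}; see also \cite{Du}. Its local version was settled in 1975 by Crandall and Rabinowitz \cite{CR}: there are exactly two solutions near the solution of ${\rm P}_{\lambda^*}$. The global version follows whenever all solutions obey a uniform bound. This is so for subcritical powers \cite{GS} and for the exponential in the plane \cite{BM,FLN}.

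For $e^u$ and $3\le n\le 9$ such a bound fails even for fixed $\lambda$. In a ball, where the problem reduces to an ordinary differential equation, there is a value of $\lambda$ with an unbounded sequence of solutions \cite{Ge,JL}. In other domains, the known bounds concern special classes of solutions. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} bounded stable solutions for $n\le9$. Figalli and Zhang \cite{FZ} bounded solutions of bounded Morse index for supercritical $f$ in convex domains. Neither result excludes solutions whose index tends to infinity as $\lambda\to\lambda^*$.

Without stability, small-energy regularity for stationary solutions of $-\Delta u=e^u$ was studied by Da Lio \cite{DL} for $n=3$, and was recently proved in all dimensions by Fu, Wang, Wang and Wu \cite{FWWW}. These are interior results. For the Dirichlet problem, one usually controls solutions near the boundary by moving planes and bounds their energy by Pohozaev's identity. The first method needs convexity of $\Omega$, and the second needs $\Omega$ to be star-shaped or similarly restricted. We know of no earlier answer to our question for $e^u$ in general three-dimensional domains, and of no energy bound for all solutions in such domains.

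Several of our tools are borrowed. The monotonicity formula \eqref{mono} is the known exponential analogue of Pacard's formula \cite{Pa}; cf.\ \cite{DH}. The symmetrization of the Newtonian kernel in Lemma \ref{hull} is common in the theory of chemotaxis \cite{SS}, and the lemma itself resembles White's maximum principle for area blow-up sets \cite{Wh}. The cone in Proposition \ref{cone} is obtained as in Lin's work on harmonic maps \cite{Li}. The constant $4\pi$ in Proposition \ref{line} is the one found by Brezis and Merle \cite{BM} in the plane.

\section{Main Results}

We first recall the known part of the solution set, since our theorems are stated in terms of it.

\subsection{Minimal and Extremal Solutions}

The following facts can be found in \cite{Br,CR,Du}. We have $0<\lambda^*<\infty$. For $\lambda<\lambda^*$ there is a pointwise minimal solution $u_\lambda$. It depends smoothly on $\lambda$, and the first Dirichlet eigenvalue of $-\Delta-\lambda f'(u_\lambda)$ is positive. As $\lambda\uparrow\lambda^*$, the functions $u_\lambda$ increase to the {\it extremal solution} $u^*$, which is bounded if $n\le9$ (see \cite{CR} for $e^u$ and \cite{CFRS} in general).

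If $u^*$ is bounded, then it is the only solution of ${\rm P}_{\lambda^*}$, and there is a function $\phi$ with
\begin{equation}\label{phi}
-\Delta\phi=\lambda^*f'(u^*)\phi,\qquad c\,\delta\le\phi\le C\delta\quad\text{in }\Omega .
\end{equation}
Here and below, $c$ and $C$ are positive constants that may change from line to line. By \cite{CR}, the solutions near $(\lambda^*,u^*)$ in $\R\times C^{2,\alpha}(\bar\Omega)$ form a smooth curve
\begin{equation}\label{curve}
u=u^*+s\phi+O(s^2),\qquad
\lambda=\lambda^*-\frac{\lambda^*\int_\Omega f''(u^*)\phi^3\D x}{2\int_\Omega f(u^*)\phi\D x}\,s^2+O(s^3).
\end{equation}
This curve carries exactly two solutions for each $\lambda$ slightly less than $\lambda^*$.

\subsection{Definitions and Formulations}

\begin{definition}{\rm
The pair $(\Omega,f)$ has the {\it two-solution property}\/ if $u^*$ is bounded and there is $\lambda'\in(0,\lambda^*)$ such that, for every $\lambda\in(\lambda',\lambda^*)$, problem ${\rm P}_\lambda$ has exactly two solutions, namely those on the curve \eqref{curve}.}
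\end{definition}

Our principal result concerns the original problem of ignition.

\begin{theorem}\label{T1}
For every smooth bounded domain $\Omega\subset\R^3$, the pair $(\Omega,e^u)$ has the two-solution property.
\end{theorem}

Its proof rests on the first of the following a priori estimates. We write $B_r(x)$ for an open ball and $B_r=B_r(0)$.

\begin{theorem}\label{T2}
Let $n=3$.
\begin{itemize}
\item[\rm(I)] There is an absolute constant $C$ such that, if $u\in C^2(\bar B_1)$ satisfies $-\Delta u=e^u$ and $u\ge-A$ with $A\ge1$, then
\[
\int_{B_{1/2}}\big[|\nabla u|^2+(u+A)e^u\big]\D x\le CA^4 .
\]
\item[\rm(II)] For $f(u)=e^u$ and $\lambda\ge\lambda_0>0$, every solution of ${\rm P}_\lambda$ satisfies $\int_\Omega|\nabla u|^2\D x\le C(\Omega,\lambda_0)$.
\end{itemize}
\end{theorem}

For star-shaped domains a much shorter argument covers all dimensions and a wide class of nonlinearities.

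\begin{theorem}\label{T3}
Let $n\ge3$ and $x\cdot\nu\ge0$ on $\partial\Omega$. Let $f$ be admissible and $u^*$ bounded. If
\begin{equation}\label{super}
\liminf_{t\to\infty}\Big[t-\frac{2n}{n-2}\,\frac{F(t)}{f(t)}\Big]>\max_{\bar\Omega}\Big[u^*+\frac{2}{n-2}\,x\cdot\nabla u^*\Big],
\end{equation}
then $(\Omega,f)$ has the two-solution property.
\end{theorem}

The left-hand side of \eqref{super} is $+\infty$ whenever $\liminf_{t\to\infty} tf(t)/F(t)>2n/(n-2)$. This includes $e^u$ and $(1+u)^p$ with $p>(n+2)/(n-2)$. The next theorem shows that some condition on $f$ at infinity is necessary, even in a ball.

\begin{theorem}\label{T4}
Let $n\ge3$ and let $\Omega$ be arbitrary. Let $f_0$ be admissible with bounded extremal solution $u^*$, and let $T_1>\max u^*$. Then there is an admissible $f$, equal to $f_0$ on $[0,T_1]$ and having the same $\lambda^*$ and $u^*$, such that ${\rm P}_\lambda$ has infinitely many solutions for every $\lambda\in(0,\lambda^*)$.
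\end{theorem}

We do not settle the case of $e^u$ in domains of dimension $n\ge4$ that are not star-shaped. Section 4 uses the fact that sets of codimension two in $\R^3$ are one-dimensional.

\section{Reduction of the Problem and \\ an Auxiliary Integral Identity}

\subsection{Splitting at a Level}

Given a solution $u$ of ${\rm P}_\lambda$ and a number $L\ge0$, we write $u=v+w$, where $v$ and $w$ vanish on $\partial\Omega$ and
\begin{equation}\label{split}
-\Delta v=\lambda f(u)\mathbf 1_{\{u\le L\}},\qquad -\Delta w=\sigma:=\lambda f(u)\mathbf 1_{\{u>L\}} .
\end{equation}
Both functions are nonnegative and belong to $W^{2,p}(\Omega)$ for all $p<\infty$. Moreover, $\|v\|_{C^1(\bar\Omega)}\le C(\Omega,f,L)$. The advantage of the next identity over Pohozaev's identity for $u$ is that each of its terms vanishes with $\sigma$.

\begin{lemma}
For every $X\in C^1(\bar\Omega;\R^n)$,
\begin{multline}\label{poh}
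\frac12\int_{\partial\Omega}(X\cdot\nu)\,w_\nu^2\D S+\int_\Omega\Big[\frac12|\nabla w|^2\dv X-\nabla w\cdot(DX\,\nabla w)\Big]\D x\\
=\lambda\int_\Omega[F(u)-F(L)]_+\dv X\D x+\int_\Omega(X\cdot\nabla v)\,\sigma\D x .
\end{multline}
\end{lemma}

\begin{proof}
By Rellich's identity, the left-hand side equals $-\int_\Omega(X\cdot\nabla w)\sigma\D x$. We substitute $w=u-v$, note that $\sigma\nabla u=\lambda\nabla[F(u)-F(L)]_+$, and integrate by parts.
\end{proof}

\subsection{Estimates for Nearcritical Values of $\lambda$}

The following assertion is the counterpart of the integral estimate in \cite[Section 4.2]{KKL}.

\begin{proposition}\label{small}
Let $u^*$ be bounded and $L>\max u^*$. Let $u_k$ solve ${\rm P}_{\lambda_k}$, where $\lambda_k\to\lambda^*$. Then $v_k\to u^*$ in $C^1(\bar\Omega)$ and $w_k\to0$ in $L^1(\Omega)$.
\end{proposition}

\begin{proof}
Put $\mathcal R(t,s)=f(t)-f(s)-f'(s)(t-s)\ge0$. Testing the equation for $u-u^*$ against $\phi$ and using \eqref{phi}, we find that every solution of ${\rm P}_\lambda$ satisfies
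\begin{equation}\label{key}
\lambda^*\int_\Omega\mathcal R(u,u^*)\,\phi\D x=(\lambda^*-\lambda)\int_\Omega f(u)\,\phi\D x .
\end{equation}
For $t\ge0$, $0\le s\le\max u^*$ and any $\gamma>0$, superlinearity and strict convexity give
\[
f(t)\le2\mathcal R(t,s)+C,\qquad |f(t)-f(s)|\le\gamma+C_\gamma\mathcal R(t,s).
\]
By the first inequality and \eqref{key}, $\int_\Omega\mathcal R(u_k,u^*)\phi\D x\le C(\lambda^*-\lambda_k)$ for large $k$. By the second, $\int_\Omega|f(u_k)-f(u^*)|\,\delta\D x\to0$. The Green operator is bounded from $L^1(\Omega,\delta\D x)$ to $L^1(\Omega)$, and so $u_k\to u^*$ in $L^1(\Omega)$.

The functions $f(u_k)\mathbf 1_{\{u_k\le L\}}$ are uniformly bounded and tend to $f(u^*)$ in measure, hence in every $L^p$ with $p<\infty$. Therefore $v_k\to u^*$ in $W^{2,p}(\Omega)$, and both assertions follow.
\end{proof}

If $u_k\le L$ for large $k$, then $u_k=v_k\to u^*$ in $C^1$. Schauder's estimates give convergence in $C^{2,\alpha}$, so that $(\lambda_k,u_k)$ eventually lies on the curve \eqref{curve}. Thus {\it the two-solution property holds provided there is $L>\max u^*$ such that}
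\begin{equation}\label{goal}
\sigma_k\equiv0\ \text{for large }k,\ \text{for every sequence as in Proposition \ref{small}.}
\end{equation}

\section{Properties of Solutions of $-\Delta u=e^u$ in $\R^3$}

Let $u$ be a bounded smooth solution of $-\Delta u=e^u$ in a bounded open set $\cO\subset\R^3$. Its {\it mass}\/ is the measure $\mu=e^u\mathbf 1_\cO\D x$. We shall show that large energy produces filaments, and that a filament carries mass greater than $4\pi$ per unit length.

Let $\bar u(x,r)$ be the mean of $u$ over $\partial B_r(x)$, where $\bar B_r(x)\subset\cO$. Then
\begin{equation}\label{mean}
-4\pi r^2\partial_r\bar u(x,r)=\mu(B_r(x)),\qquad \bar u(x,r)\le\log(6/r^2).
\end{equation}
Indeed, the equality and Jensen's inequality give $\partial_re^{-\bar u}\ge r/3$. Multiplying the equation by $X\cdot\nabla u$, where $X$ has compact support, we get
\begin{equation}\label{stress}
\int\Big[\Big(\frac12|\nabla u|^2-e^u\Big)\dv X-\nabla u\cdot(DX\,\nabla u)\Big]\D x=0 .
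\end{equation}
Radial fields yield $r\int_{\partial B_r}(\frac12|\nabla u|^2-e^u-u_r^2)=\int_{B_r}(\frac12|\nabla u|^2-3e^u)$. Together with \eqref{mean}, this shows that
\[
E(x,r)=\frac1r\int_{B_r(x)}\Big(\frac12|\nabla u|^2-e^u\Big)\D y+8\pi\big[\bar u(x,r)+2\log r\big]
\]
satisfies
\begin{equation}\label{mono}
\partial_rE(x,r)=\frac1r\int_{\partial B_r(x)}\Big(u_r+\frac2r\Big)^2\D S\ge0 .
\end{equation}

\subsection{Tame Sequences and Their Blow-up Sets}

Let $N\mu(x)=\frac1{4\pi}\int|x-y|^{-1}\D\mu(y)$. The function $h=u-N\mu$ is harmonic in $\cO$. For $x\in\cO$ and $r>0$ we define
\begin{align*}
\rho(x)&=\max\{t:\ B_t(x)\subset\cO,\ \ t^2e^u\le1\text{ in }B_t(x)\},\\
\ell(x)&=\max\{t:\ B_t(x)\subset\cO,\ \ t|\nabla h|\le1\text{ in }B_t(x)\},\\
q(x,r)&=\frac{r}{2\pi^2}\int\frac{\D\mu(y)}{r^2+|x-y|^2}.
\end{align*}
The functions $\rho$ and $\ell$ are positive and $1$-Lipschitz, and
\begin{equation}\label{touch}
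\rho(x)^2\max_{\bar B_{\rho(x)}(x)}e^u=1\qquad\text{if }\rho(x)<\dist(x,\partial\cO).
\end{equation}
{\it Rescaling at $(x,r)$}\/ means passing to the solution $u(x+r\,\cdot)+2\log r$. This divides $\rho$, $\ell$ and masses by $r$, and it preserves $q$ and $E$ at corresponding points and radii.

A sequence $(u_k,\cO_k)$ is called {\it tame}\/ if $\ell_k(0)\to\infty$ and $q_k(0,1)$ is bounded. For such a sequence there are constants $c_k$ such that
\begin{equation}\label{rep}
u_k(x)=c_k+\frac1{4\pi}\int\Big[\frac1{|x-y|}-\frac1{\sqrt{1+|y|^2}}\Big]\D\mu_k(y)+o(1)\quad\text{in }C^1_{loc}(\R^3).
\end{equation}
The kernel and its $x$-gradient are $O(|y|^{-2})$ at infinity. Hence, for each $R\ge1$,
\begin{equation}\label{loc}
u_k=c_k+N(\mu_k|_{B_{2R}})+O(1)\quad\text{in }C^1(B_R).
\end{equation}
In particular, $e^{c_k}\le C\mu_k(B_1)\le Cq_k(0,1)$. Thus $c_k$ is bounded above, and $c_k\to-\infty$ if $q_k(0,1)\to0$.

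We always pass to a subsequence along which $\mu_k$ converges weakly to a Radon measure $\mu_\infty$ and $\min\{\rho_k,1\}$ converges locally uniformly. The zero set $\Sigma$ of the latter limit is the {\it blow-up set}. Near any point outside $\Sigma$ the functions $e^{u_k}$ are bounded, and so $u_k-c_k$ is bounded in $C^1$ there. In view of \eqref{touch}, it follows that
\begin{equation}\label{nonempty}
\Sigma\cap\bar B_1\ne\emptyset\qquad\text{if }c_k\to-\infty\text{ and }\rho_k(0)\le1 .
\end{equation}

We shall twice restrict a tame sequence to a fixed bounded open set $Z$ and rescale it at $(x_k,r_k)$, where $r_k\to0$ and $x_k$ stays in a compact subset of $Z$. By \eqref{loc}, the harmonic parts of the restrictions have locally bounded gradients in $Z$. Therefore the new sequence again satisfies $\ell_k(0)\to\infty$.

\begin{lemma}\label{hull}
Let a tame sequence satisfy $c_k\to-\infty$, and let $a\in\R^3$. Then the restriction of $|x-a|$ to $\Sigma$ has no local maximum.
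\end{lemma}

\begin{proof}
First we show that
\begin{equation}\label{infty}
\int_{B_t(p)}|\nabla u_k|^2\D x\to\infty\qquad\text{for all }p\in\Sigma,\ t>0 .
\end{equation}
Let $x_k$ maximize $(t/2-|x-p|)^2e^{u_k(x)}$ over $B_{t/2}(p)$. The maximum tends to infinity by \eqref{touch}. Rescale at $(x_k,r_k)$ with $r_k=e^{-u_k(x_k)/2}$. The new solution vanishes at the origin and does not exceed $\log4$ in $B_2$. By Harnack's inequality it is bounded in $\bar B_1$, whence $E_k(x_k,r_k)\ge-C$. By \eqref{mono}, $E_k(x_k,t/2)\ge-C$. On the other hand, \eqref{loc} gives $\bar u_k(x_k,t/2)=c_k+O(1)\to-\infty$. This proves \eqref{infty}.

Suppose that a local maximum is attained at $p\in\Sigma$. Moving $a$ away from $p$ along a ray, we may assume that $a\ne p$ and that the maximum is strict. Then there are $s>0$ and $R\in(0,|p-a|)$ such that the compact set
\[
K=\{s\le|x-p|\le3s\}\setminus B_R(a)
\]
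is disjoint from $\Sigma$. Put $\psi(x)=(|x-a|^2-R^2)_+$ and $Y(x)=\zeta(x)\psi(x)(x-a)$, where $\zeta\in C_0^\infty(B_{3s}(p))$ equals $1$ on $B=B_{2s}(p)$. We have $\int Y\cdot\nabla u_k\D\mu_k=-\int\dv Y\D\mu_k=O(1)$. Inserting \eqref{loc} and symmetrizing, we obtain, for a large fixed ball $B'$,
\[
\iint_{B'\times B'}\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^3}\D\mu_k(x)\D\mu_k(y)=O(1).
\]

The pairs outside $B\times B$ contribute $O(1)$. This is clear for those with $|x-y|\ge s$. In the remaining pairs both points lie outside $B_s(p)$, so the integrand vanishes unless one of them is in $K$. The integrand is $O(|x-y|^{-1})$, and $N(\mu_k|_{B'})$ is bounded on $K$.

For $x,y\in B$, the numerator equals
\[
\tfrac12[\psi(x)+\psi(y)]\,|x-y|^2+\tfrac12[\psi(x)-\psi(y)]\big(|x-a|^2-|y-a|^2\big),
\]
and both terms are nonnegative. Since $\psi(p)>0$, there is a small ball $B''$ centred at $p$ for which
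\[
\int_{\R^3}|\nabla N(\mu_k|_{B''})|^2\D x=\int_{B''}N(\mu_k|_{B''})\D\mu_k\le C .
\]
The gradient of $u_k-N(\mu_k|_{B''})$ is bounded near $p$, which contradicts \eqref{infty}.
\end{proof}

We write $x=(x',x_3)$ and measure the mass near the plane $x_3=0$ by
\[
S_k=\int(1+|y_3|)^{-3/2}\D\mu_k(y).
\]
Note that $q_k(0,1)\le CS_k$.

\begin{lemma}\label{slice}
Let a tame sequence satisfy $c_k\to-\infty$ and $\rho_k(0)=1$, and let $\Sigma$ be disjoint from the plane $x_3=0$. Then for every $\gamma>0$ there is a finite set $\Sigma_\gamma\subset\Sigma$ such that $\min_{p\in\Sigma_\gamma}q_k(p,1)\le\gamma S_k$ for all $k$.
\end{lemma}

\begin{proof}
By \eqref{nonempty} and a reflection, we may assume that $\Sigma\cap\bar B_1$ contains a point with $x_3>0$. Fix an integer $j\ge2$ and maximize the distance from $(0,0,H)$ over $\Sigma\cap\{|x'|\le j,\ 0\le x_3\le2\}$. If $H$ is large, a maximum point $p_j$ lies below the plane $x_3=2$. By hypothesis it lies above the plane $x_3=0$. Hence $|p_j'|=j$ by Lemma \ref{hull}. Putting $b=1+|y_3|$, we have
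\[
\sum_{j=2}^{J+1}\frac1{1+|y-p_j|^2}\le\sum_{j=2}^{J+1}\frac{C}{b^2+(|y'|-j)^2}\le C\min\Big\{\frac1b,\frac J{b^2}\Big\}\le\frac{C\sqrt J}{b^{3/2}} .
\]
Thus the least of the $J$ numbers $q_k(p_j,1)$ is at most $CJ^{-1/2}S_k$, and it remains to take $J$ large.
\end{proof}

\subsection{Uniform Bound for Solutions with Small Mass}

We need a regularity criterion whose hypothesis does not involve the Dirichlet integral.

\begin{proposition}\label{reg}
There is $\eps_0\in(0,1)$ such that $\ell(x)\ge r/\eps_0$ and $q(x,r)\le\eps_0$ imply $\rho(x)>r$.
\end{proposition}

\begin{proof}
Call $(x,r)$ an {\it $\eps$-bad pair}\/ if $\ell(x)\ge r/\eps$, $q(x,r)\le\eps$ and $\rho(x)\le r$. If $\eps<1$, such a pair satisfies $r^2\sup e^u\ge1$ by \eqref{touch}. So it suffices to find $\eps<1$ for which every $\eps$-bad pair gives rise to another one, for the same solution, with at most half the radius.

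Suppose that there is no such $\eps$. After rescaling, we obtain $\eps_k\to0$ and solutions $u_k$ for which $(0,1)$ is $\eps_k$-bad, whereas no pair with $r\le1/2$ is. This sequence is tame and $c_k\to-\infty$. By \eqref{nonempty}, $\Sigma$ has a point in $\bar B_1$. The component of $\Sigma\cap\bar B_2$ containing this point reaches $\partial B_2$. Indeed, otherwise $\Sigma$ would have a nonempty compact, relatively open subset, contrary to Lemma \ref{hull}. After a rotation, the projection of $\Sigma\cap\bar B_2$ to the $x_3$-axis therefore contains an interval $I$ of length one.

We have $\mu_k(B_{10})\le C\eps_k$. The Hardy--Littlewood maximal inequality, applied to the projection of $\mu_k|_{B_{10}}$, gives $z_k\in I$ such that
\begin{equation}\label{HL}
\mu_k\big(B_{10}\cap\{|x_3-z_k|\le t\}\big)\le C\eps_kt\qquad\text{for all }t>0 .
\end{equation}
Let $x_k$ minimize $\rho_k(x)/(3-|x'|)$ over the disc $\{x_3=z_k,\ |x'|<3\}$, and put $r_k=\rho_k(x_k)$. The minimum tends to zero, because the disc meets $\Sigma\cap\bar B_2$. Moreover, $\rho_k\ge r_k/2$ at the points of the disc within distance $(3-|x_k'|)/2$ of $x_k$.

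Restrict $u_k$ to $B_{10}$ and rescale at $(x_k,r_k)$, marking the new objects by a tilde. By \eqref{HL}, $\tilde S_k\le C\eps_k$. Thus the new sequence is tame and satisfies the hypotheses of Lemma \ref{slice}. Along a subsequence, some $p\in\tilde\Sigma$ has $\tilde q_k(p,1)\le\eps_k/2$. Put $y_k=x_k+r_kp$. The mass outside $B_{10}$ contributes at most $Cr_kq_k(0,1)$ to $q_k(y_k,r_k)$. Hence
\[
q_k(y_k,r_k)\le\eps_k/2+Cr_k\eps_k,\qquad \ell_k(y_k)\ge\eps_k^{-1}-5,\qquad \rho_k(y_k)=o(r_k).
\]
So $(y_k,r_k)$ is $\eps_k$-bad for large $k$, which is a contradiction.
\end{proof}

It follows that every tame sequence satisfies
\begin{equation}\label{lower}
\liminf_{k\to\infty}q_k(p,r)\ge\eps_0\qquad\text{for all }p\in\Sigma,\ r>0 .
\end{equation}
In particular, $\Sigma\subset\supp\mu_\infty$, because $\limsup_kq_k(p,r)=O(r)$ as $r\to0$ when $p\notin\supp\mu_\infty$.

\subsection{Bounds for the Mass of Filaments}

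The next proposition is the central step. It is essential that its inequality is strict.

\begin{proposition}\label{line}
If the blow-up set of a tame sequence contains an open segment $I$ of length $|I|$, then $\mu_\infty(I)>4\pi|I|$.
\end{proposition}

\begin{proof}
Suppose that $\mu_\infty(I)\le4\pi|I|$. We may assume that $I$ lies on the $x_3$-axis $\Gamma$.

{\it Step 1: reduction to a uniform filament.} Let $g$ be the density of the absolutely continuous part of $\mu_\infty|_I$. For almost every $p\in I$ we have $\mu_\infty(B_r(p)\setminus\Gamma)=o(r)$; see \cite[Theorem 2.56]{AFP}. Together with Lebesgue's differentiation theorem, this shows that, for almost every $p\in I$, the measures $r^{-1}\mu_\infty(p+r\,\cdot)$ tend to $g(p)\mathcal H^1|_\Gamma$ as $r\to0$. Fix such a point with $g(p)\le4\pi$. Then $\limsup_kq_k(p,r)$ is bounded for $r\le1$.

Rescaling at $p$, with radii that tend to zero sufficiently slowly, gives a new tame sequence. We keep the same notation for it. It satisfies
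\[
\mu_\infty=g\,\mathcal H^1|_\Gamma\ \text{ with a constant }g\le4\pi,\qquad\Sigma=\Gamma .
\]
Here $\Gamma\subset\Sigma$ by construction, and $\Sigma\subset\supp\mu_\infty$ gives the reverse inclusion.

{\it Step 2: choice of a cross-section.} The functions $\varrho_k(z)=\min_{|x'|\le1}\rho_k(x',z)$ are positive and continuous, and tend to zero uniformly on $[-2,2]$. Let $Z=\{|x'|<1,\ |x_3|<3\}$ and
\[
U_k(z,t)=\frac1{4\pi}\int_Z\frac{\D\mu_k(y)}{\sqrt{(z-y_3)^2+t^2}},\qquad
W(z,t)=\int_{-1}^1\frac{\D s}{\sqrt{(z-s)^2+t^2}} .
\]
Both functions solve $V_{zz}+V_{tt}+t^{-1}V_t=0$ for $t>0$. For fixed $t$ we have $\lim_kU_k(0,t)\le W(0,t)+2\log3$, and $W(0,t)\to\infty$ as $t\to0$. Hence we can choose positive $\gamma_k\to0$ so slowly that the minimum of
\[
V_k=U_k-(1+\gamma_k)W\quad\text{over}\quad\{|z|\le2,\ \varrho_k(z)\le t\le1\}
\]
tends to $-\infty$. Where $|z|=2$ or $t=1$, we have $W\le2$, and so $V_k$ is bounded below there. By the maximum principle, the minimum is attained at a point $(z_k,r_k)$ with $r_k=\varrho_k(z_k)$.

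For $R\ge1$ put
\[
K_R(s)=(s^2+1)^{-1/2}-(s^2+R^2)^{-1/2}.
\]
This function is nonnegative and nonincreasing in $|s|$, and $\int_\R K_R\D s=2\log R$. For $1\le R\le1/r_k$, the inequality $V_k(z_k,r_k)\le V_k(z_k,Rr_k)$ therefore gives
\[
U_k(z_k,r_k)-U_k(z_k,Rr_k)\le2(1+\gamma_k)\log R .
\]

Choose $x_k=(x_k',z_k)$ with $|x_k'|\le1$ and $\rho_k(x_k)=r_k$. Then $x_k'\to0$, because $\Sigma=\Gamma$. Restrict $u_k$ to $Z$ and rescale at $(x_k,r_k)$. The last inequality becomes
\begin{equation}\label{KR}
\frac1{4\pi}\int K_R(y_3)\D\tilde\mu_k(y)\le2(1+\gamma_k)\log R,\qquad1\le R\le1/r_k .
\end{equation}
Since $K_{2R}\ge c/R$ on $[-R,R]$ and $\tilde\mu_k(\R^3)\le C/r_k$, we get $\tilde\mu_k(\{|y_3|\le R\})\le CR\log(2R)$ for all $R\ge1$. Thus
\begin{equation}\label{Sk}
\tilde S_k\le C,
\end{equation}
and the new sequence is tame. Furthermore, $\tilde\rho_k(0)=1$, and $\tilde\rho_k\ge1$ on any bounded part of the plane $x_3=0$ for large $k$. If $\tilde c_k\to-\infty$ along a subsequence, then Lemma \ref{slice} and \eqref{Sk} contradict \eqref{lower}. Hence $\tilde c_k\ge-C$.

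{\it Step 3: the mass near the cross-section.} By convexity of $t^{-1/2}$,
\[
\tfrac12\big(|x-y|^{-1}+|x+y|^{-1}\big)\ge(|x|^2+|y|^2)^{-1/2}.
\]
We combine this with \eqref{rep}, the inequality $K_R(|y|)\le K_R(y_3)$ and \eqref{KR}. Locally uniformly in $|x|\ge1$,
\[
\frac{\tilde u_k(x)+\tilde u_k(-x)}2\ge\tilde c_k-\frac1{4\pi}\int K_{|x|}(|y|)\D\tilde\mu_k(y)+o(1)\ge-C-2\log|x|+o(1).
\]
The set $G_R=\{1\le|x|\le R,\ |x_3|\le1\}$ is symmetric about the origin. By convexity of the exponential,
\[
\liminf_{k\to\infty}\tilde\mu_k(G_R)\ge c\int_{G_R}|x|^{-2}\D x ,
\]
with $c$ independent of $R$. The right-hand side tends to infinity with $R$, which contradicts \eqref{Sk}.
\end{proof}

\begin{proposition}\label{cone}
There is $\eps_1\in(0,1)$ such that the conditions
\[
\ell(x)>r/\eps_1,\qquad E(x,\eps_1r)\ge1/\eps_1,\qquad E(x,r/\eps_1)\le(1+\eps_1)E(x,\eps_1r)
\]
imply $q(x,r)\ge2+\eps_1$.
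\end{proposition}

\begin{proof}
Otherwise, rescaling gives a tame sequence with
\[
\limsup_k q_k(0,1)\le2,\qquad E_k(0,1)\to\infty,\qquad E_k(0,s)/E_k(0,1)\to1\ \text{ for all }s>0 .
\]
Put $\Lambda_k=E_k(0,1)-8\pi c_k\ge E_k(0,1)-C$. Since $\bar u_k(0,s)=c_k+O(1)$, the definition of $E$ gives $\int_{B_s}|\nabla u_k|^2\D x=(2s+o(1))\Lambda_k$. Along a subsequence, the measures $|\nabla u_k|^2\D x/(2\Lambda_k)$ converge to a measure $\tau$ with $\tau(B_s)=s$ and $\supp\tau\subset\Sigma$. By \eqref{mono}, the integral of $(\partial_ru_k)^2$ over any fixed annulus centred at the origin is $o(\Lambda_k)$.

Take $X=\varphi(x)x$ in \eqref{stress}, with $\varphi\in C_0^\infty(\R^3\setmin\{0\})$, and divide by $\Lambda_k$. In the limit, $\int(\varphi+x\cdot\nabla\varphi)\D\tau=0$. Hence $t\int\varphi(tx)\D\tau$ is independent of $t>0$, and $\supp\tau$ is a union of rays issuing from the origin.

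Next take $X=\varphi(|x|)\xi$, where $\xi$ is a unit vector and $\varphi$ has compact support and equals $1$ near zero. In the limit, $\int\varphi'(|x|)\,\xi\cdot x/|x|\D\tau=0$. If $\supp\tau$ were the single ray with direction $\xi$, this integral would equal $-1$.

Thus $\Sigma$ contains two distinct rays, and Proposition \ref{line} gives $\mu_\infty(B_s)>8\pi s$ for all $s>0$. Consequently,
\[
\liminf_kq_k(0,1)\ge\frac1{2\pi^2}\int_0^\infty\frac{2s\,\mu_\infty(B_s)}{(1+s^2)^2}\D s>\frac4\pi\int_0^\infty\frac{2s^2\D s}{(1+s^2)^2}=2,
\]
which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T2}}

By \eqref{mean}, the average of $q$ over many scales cannot be much greater than $2$. Proposition \ref{cone} therefore limits the number of scales at which the energy is large. This gives assertion (I), from which we then derive estimates near the boundary.

\subsection{Interior Estimates}

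\begin{lemma}\label{log}
Let $-\Delta u=e^u$ and $u\ge-A$ in a neighbourhood of $\bar B_4\subset\R^3$, where $A\ge1$. Put $T=A+\log\big(1+\int_{B_2}|\nabla u|^2\D x\big)$. Then, with an absolute constant $C$,
\[
\int_{B_1}(u+A)e^u\D x+\int_{B_{1/2}}|\nabla u|^2\D x\le CT^4 .
\]
\end{lemma}

\begin{proof}
Take $\cO=B_3$. Integrating the equality in \eqref{mean} from $r$ to $4r/3$ and using the bounds on $\bar u$, we get
\begin{equation}\label{mass}
\mu(B_3)\le CA,\qquad\mu(B_r(x))\le Cr\big[A+\log^+(1/r)\big]\quad(x\in B_1,\ r>0).
\end{equation}
The norms of $u$ and $N\mu$ in $L^1(B_3)$ are thus at most $CA$. Hence $|h|+|\nabla h|\le CA$ in $B_2$, and $\ell\ge c_0/A$ in $B_1$ for some absolute $c_0\in(0,1)$. For $x\in B_1$ and $0<s<1$,
\begin{equation}\label{avq}
\int_s^1q(x,r)\frac{\D r}r\le\frac1{4\pi}\int\frac{\D\mu(y)}{\max\{|x-y|,s\}}=\bar u(x,s)-h(x)\le2\log\frac1s+CA .
\end{equation}

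Let $s=e^{-MT}$. We claim that $E(x,s)\le1/\eps_1$ for all $x\in B_1$, provided $M$ is a large absolute constant. Suppose that this fails at some $x$. Since $E(x,1)\le Ce^T$, the nondecreasing function $\log E(x,\cdot)$ increases by at most $CT$ on $[s,1]$. Hence
\[
\int_{s/\eps_1}^{c_0\eps_1/A}\log\frac{E(x,r/\eps_1)}{E(x,\eps_1r)}\,\frac{\D r}r\le CT .
\]
By Chebyshev's inequality, the hypotheses of Proposition \ref{cone} hold on a set of radii whose measure with respect to $\mathrm dr/r$ is at least $(M-C)T$. Here $C$ does not depend on $M$. Then \eqref{avq} gives $(2+\eps_1)(M-C)\le2M+C$, which is false for large $M$. This proves the claim, and we fix $M$.

The claim, \eqref{mass} and $u\ge-A$ yield $\int_{B_s(x)}|\nabla u|^2\le CTs$. Since $0\le\bar u(x,s)+A\le CT$, Poincar\'e's inequality gives $\int_{B_s(x)}(u+A)^2\le CT^2s^3$. Let $\zeta\ge0$ be a standard cutoff function in $B_s(x)$ that equals $1$ on $B_{s/4}(x)$. Testing the equation against $\zeta(u+A)$, we get
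\begin{equation}\label{ball}
\int_{B_{s/4}(x)}(u+A)e^u\le\int\zeta|\nabla u|^2-\frac12\int(u+A)^2\Delta\zeta\le CT^2s .
\end{equation}

Put $s'=\kappa s/T$, where $\kappa$ is a small absolute constant, and let $G=\{x\in B_1: e^{u(x)}>(s')^{-2}\}$. For $x\in G$ we have $\rho(x)<s'$ and $\ell(x)\ge s'/\eps_0$, and so $q(x,s')>\eps_0$ by Proposition \ref{reg}. By \eqref{mass}, the mass outside $B_{s/8}(x)$ contributes at most $CTs'/s=C\kappa\le\eps_0/2$ to $q(x,s')$. Hence $\mu(B_{s/8}(x))\ge cs'$.

It follows that a maximal $(s/4)$-separated subset of $G$ has at most $CT^2/s$ points, and \eqref{ball} gives $\int_G(u+A)e^u\le CT^4$. On $B_1\setminus G$ we have $u+A\le CT$. This proves the bound for the first integral.

Finally, $N\mu=u-h\le u+CA$ in $B_1$, and so
\[
\int_{\R^3}|\nabla N(\mu|_{B_1})|^2\D x\le\int_{B_1}N\mu\D\mu\le CT^4 .
\]
The gradient of $u-N(\mu|_{B_1})$ is at most $CA$ in $B_{1/2}$, which gives the bound for the second integral.
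\end{proof}

\begin{proof}[Proof of assertion {\rm(I)}]
For $x\in B_1$ put $r=(1-|x|)/5$ and $\Phi(x)=\int_{B_{r/2}(x)}|\nabla u|^2$, and let $\Phi_*=\sup\Phi<\infty$. A covering by a bounded number of balls gives $\int_{B_{2r}(x)}|\nabla u|^2\le C\Phi_*$. We rescale at $(x,r)$ and apply Lemma \ref{log} with $A+2\log(1/r)$ in place of $A$. This gives
\[
\int_{B_r(x)}(u+A)e^u+\Phi(x)\le Cr\Big[A+\log\frac1r+\log(1+\Phi_*)\Big]^4\le C\big[A+\log(1+\Phi_*)\big]^4 .
\]
Taking the supremum over $x$, we obtain $\Phi_*\le CA^4$. The right-hand side is therefore at most $CA^4$, and a finite covering of $B_{1/2}$ completes the proof.
\end{proof}

\subsection{Estimates Near the Boundary}

Let $n=3$, $f(u)=e^u$ and $\lambda\ge\lambda_0$. For the splitting \eqref{split} of a solution of ${\rm P}_\lambda$, put
\[
\mathcal E=\int_\Omega|\nabla w|^2\D x=\int_\Omega w\sigma\D x,\qquad\mathcal B=\int_{\partial\Omega}w_\nu^2\D S .
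\]
In this subsection, constants depend only on $\Omega$, $\lambda_0$ and $L$. We have $\lambda[F(u)-F(L)]_+\le\sigma$. Hence \eqref{poh}, with a fixed field $X$ equal to $\nu$ on $\partial\Omega$, gives
\begin{equation}\label{BE}
\mathcal B\le C\Big(\mathcal E+\int_\Omega\sigma\D x\Big).
\end{equation}
The next lemma provides an inequality in the opposite direction, with a small constant, for the part of $\mathcal E$ located near the boundary.

\begin{lemma}\label{bdry}
There are $\eta>0$ and $d_0\in(0,1/2)$ with the following properties.
\begin{itemize}
\item[\rm(a)] If $w(x)\ge1$ and $d=\min\{\delta(x),d_0\}$, then $w\ge\eta$ in $B_{d/4}(x)$.
\item[\rm(b)] For $0<t\le d_0$ we have $\int_{\{w\ge1,\ \delta\le t\}}w\sigma\D x\le C\sqrt t\,\mathcal B$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\omega$ be the mean of $w$ over $B_{d/2}(x)$. Since $w$ is nonnegative and superharmonic, $w\ge8\omega/27$ in $B_{d/4}(x)$. So it suffices to find a small $\gamma>0$ such that $\omega\le\gamma$ and $d_0^2\le\gamma$ imply $w(x)<1$.

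Assume these two inequalities and take $\cO=B_{d/4}(x)$. Testing $-\Delta w=\sigma$ against a cutoff function gives $\int_\cO\sigma\le C\gamma d$. The function $\hat u=u+\log\lambda$ solves $-\Delta\hat u=e^{\hat u}$, and its mass in $\cO$ is at most $C\gamma d+Cd^3\le C\gamma d$. The mean of $|\hat u|$ over $\cO$ is bounded, because $v$ is bounded. Hence the mean of $|h|$ is bounded too, and $\ell(x)\ge cd$.

For $r=\eps_0cd$ we have $q(x,r)\le C\gamma$. If $\gamma$ is small, Proposition \ref{reg} gives $\sigma\le r^{-2}$ in $B_r(x)$. Splitting the potential at the distance $\gamma^{1/3}d\le r$ from $x$, we find that $N(\sigma\mathbf 1_\cO)(x)\le C\gamma^{2/3}$. The function $w-N(\sigma\mathbf 1_\cO)$ is harmonic in $\cO$ and does not exceed $w$, so its value at $x$ is at most $8\gamma$. Therefore $w(x)\le C\gamma^{2/3}<1$ for small $\gamma$.

(b) We take $d_0$ so small that $\Omega$ has interior tangent balls of radius $d_0$ at all boundary points. Let $w(x)\ge1$ and $d=\delta(x)\le d_0$, and let $\bar x$ be the boundary point nearest to $x$. If $\xi\in\partial\Omega$ and $|\xi-\bar x|\le cd$, then $y=\xi-d\nu(\xi)$ satisfies $|y-x|\le d/8$. By (a), $w\ge\eta$ in $B_{d/8}(y)$. Comparison with a radial harmonic function in $B_d(y)\setminus B_{d/8}(y)$ gives $|w_\nu(\xi)|\ge\eta/(7d)$. Therefore
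\begin{equation}\label{patch}
\int_{\partial\Omega\cap B_{2\delta(x)}(x)}w_\nu^2\D S\ge c .
\end{equation}

Now fix $d\le d_0$ and choose a maximal $(d/8)$-separated subset $\{x_i\}$ of the set $\{w\ge1,\ d/2<\delta\le d\}$. The balls $B_{2d}(x_i)$ have bounded overlap, so by \eqref{patch} there are at most $C\mathcal B$ points $x_i$. After rescaling at $(x_i,d/4)$, the function $\hat u$ is bounded below by $-C\log(1/d)$. Assertion (I) and the inequality $w\le u$ give
\[
\int_{B_{d/8}(x_i)}w\sigma\D x\le Cd\log^4(1/d)\le C\sqrt d .
\]
It remains to sum over $i$, and then over $d=2^{-j}t$, $j\ge0$.
\end{proof}

\begin{proof}[Proof of assertion {\rm(II)}]
Take $L=0$, so that $w=u$. Then $\int_\Omega\sigma\le\mathcal E+C$, and \eqref{BE} gives $\mathcal B\le C(\mathcal E+1)$. The set $\{u<1\}$ contributes at most $C$ to $\mathcal E=\int_\Omega u\sigma$. By assertion (I), the set $\{\delta>t\}$ contributes at most a constant $C_t$. Lemma \ref{bdry}(b) now yields $\mathcal E\le C+C_t+C\sqrt t\,(\mathcal E+1)$, and we fix $t$ sufficiently small.
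\end{proof}

\section{Proof of Theorems \ref{T1}, \ref{T3} and \ref{T4}}

\subsection{Verification of the Two-Solution Property}

By Section 3.2, it suffices to check \eqref{goal}. Let $u_k$ be a sequence as in Proposition \ref{small}.

\begin{proof}[Proof of Theorem \ref{T1}]
The extremal solution is bounded, since $n=3$. Take $L=\max u^*+2$ and suppose that $\sigma_k\not\equiv0$ along a subsequence, so that $\mathcal E_k>0$. As $v_k\to u^*$ uniformly, we have $w_k\ge1$ on $\{u_k>L\}$ for large $k$. Hence $\int_\Omega\sigma_k\le\mathcal E_k$, and \eqref{BE} gives $\mathcal B_k\le C\mathcal E_k$.

Since $w_k\to0$ in $L^1(\Omega)$, Lemma \ref{bdry}(a) implies that
\[
t_k=\sup\{\delta(x):u_k(x)>L\}\to0 .
\]
By Lemma \ref{bdry}(b), $\mathcal E_k\le C\sqrt{t_k}\,\mathcal B_k\le C\sqrt{t_k}\,\mathcal E_k$, which is impossible for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
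Denote by $\Theta(t)$ the expression in brackets on the left of \eqref{super}, and by $m$ the right-hand side. Choose $\gamma>0$ and $L>\max u^*$ so that $\Theta(t)\ge m+2\gamma$ for $t>L$. Take $X=x$ in \eqref{poh}. The boundary term is nonnegative, and so
\[
\frac{n-2}2\int_\Omega w_k\sigma_k\D x\le\int_\Omega\Big[n\,\frac{F(u_k)}{f(u_k)}+x\cdot\nabla v_k\Big]\sigma_k\D x .
\]
Substituting $w_k=u_k-v_k$, we obtain
\[
\int_\Omega\Big[\Theta(u_k)-v_k-\frac2{n-2}\,x\cdot\nabla v_k\Big]\sigma_k\D x\le0 .
\]
Since $v_k\to u^*$ in $C^1(\bar\Omega)$, the bracket is at least $\gamma$ on $\{u_k>L\}$ for large $k$. Hence $\sigma_k\equiv0$.
\end{proof}

\subsection{Nonlinearities with Infinitely Many Solutions}

\begin{proof}[Proof of Theorem \ref{T4}]
Any admissible function that equals $f_0$ on $[0,T_1]$ has the same minimal solutions $u_\lambda$. Identity \eqref{key} remains valid for it and excludes solutions with $\lambda>\lambda^*$. Thus $\lambda^*$ and $u^*$ are unchanged as well.

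Fix $p\in(1,\frac{n+2}{n-2})$. Let $f_1$ be admissible and equal to $f_0$ on $[0,T_1]$, with $f_1''(t)=t^{p-2}$ for large $t$. Let $\beta$ be a smooth convex function that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$ and satisfies $\beta''(t)=t^{p-2}$ for large $t$. Let $I_1\subset I_2\subset\dots$ be compact intervals exhausting $(0,\lambda^*)$. We construct inductively $M_j>0$ and $T_{j+1}>T_j+1$ such that, for
\[
f_{j+1}(t)=f_j(t)+M_j\beta(t-T_j)
\]
and every $\lambda\in I_j$, problem ${\rm P}_\lambda$ has a solution with $T_j<\max u<T_{j+1}$. This suffices. Indeed, $f=\lim f_j$ is admissible and equals $f_{j+1}$ on $[0,T_{j+1}]$, so all these functions solve the problem for $f$.

Suppose that $f_j$ and $T_j$ are given. Let $F_{j+1}$ be the primitive of $f_{j+1}$, and consider on $H_0^1(\Omega)$ the functional
\[
J_\lambda(z)=\frac12\int_\Omega|\nabla z|^2\D x-\lambda\int_\Omega\big[F_{j+1}(u_\lambda+z_+)-F_{j+1}(u_\lambda)-f_{j+1}(u_\lambda)z_+\big]\D x .
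\]
Its critical points $z$ are nonnegative. Since the growth is subcritical, they give classical solutions $u=u_\lambda+z$.

Consider the pairs $(\lambda,u)$ such that $\lambda\in I_j$ and $u$ is a nonminimal solution with $\max u\le T_j$. This set does not depend on $M_j$. It is compact in $\R\times C^2(\bar\Omega)$ by elliptic estimates and by the implicit function theorem at the minimal solutions. On this set,
\[
J_\lambda(u-u_\lambda)=\lambda\int_\Omega\Big[\frac{f_j(u)+f_j(u_\lambda)}2\,(u-u_\lambda)-\int_{u_\lambda}^uf_j(t)\D t\Big]\D x>0
\]
by strict convexity. Hence these values are bounded below by some $\gamma>0$ independent of $M_j$. (If the set is empty, we take $\gamma=1$.)

A point has zero capacity. So there is a nonnegative $\zeta\in C_0^\infty(\Omega)$ such that $\zeta\ge T_j+1$ on some ball and $\frac12\int_\Omega|\nabla\zeta|^2<\gamma$. We choose $M_j$ so large that $J_\lambda(\zeta)<0$ for all $\lambda\in I_j$.

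Since the first eigenvalue of $-\Delta-\lambda f_{j+1}'(u_\lambda)$ is positive, $J_\lambda(z)\ge c\|z\|_{H^1}^2$ near $z=0$. Since $f_{j+1}(t)/t^p$ has a finite positive limit, the Ambrosetti--Rabinowitz condition holds uniformly in $\lambda\in I_j$. The mountain pass theorem \cite{AR} gives a critical point $z_\lambda$ with
\[
0<J_\lambda(z_\lambda)\le\max_{0\le s\le1}J_\lambda(s\zeta)\le\frac12\int_\Omega|\nabla\zeta|^2\D x<\gamma .
\]
By the choice of $\gamma$, we have $\max(u_\lambda+z_\lambda)>T_j$.

Finally, the inequality $J_\lambda(z_\lambda)<\gamma$ and the Ambrosetti--Rabinowitz condition bound $z_\lambda$ in $H_0^1(\Omega)$ uniformly in $\lambda\in I_j$. The subcritical bootstrap then bounds $z_\lambda$ in $L^\infty(\Omega)$. Any sufficiently large $T_{j+1}$ completes the induction.
\end{proof}

\end{document}
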